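\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,times}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{satz}{Theorem}[section]
\newtheorem{definition}[satz]{Definition}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{koro}[satz]{Corollary}
\newtheorem{notation}[satz]{Notation}
\newenvironment{proof}{\par\noindent{\it Proof:}\hspace{7pt}}{\hfill$\blacksquare$\par\vspace{10pt}}

\newcommand{\e}{\mathrm{e}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Many--Body Localization and Vanishing DC--Conductivity for Translation Invariant Interactions in a Random Field}
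\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider infinite quantum chains in an i.i.d.\ random field, with a weak and exponentially decaying interaction. The field, one real number per site, is the only disorder: the interaction is deterministic and translation invariant. For almost every such interaction, and all small coupling constants outside a thin set, we prove many--body localization at all energies, without any hypothesis on level statistics. The conserved observables are quasi--local and form a maximal abelian algebra, the light cone is logarithmic, and the chain does not thermalize. The charge and the energy that cross a bond stay bounded for all times. At every temperature the AC--conductivity measure integrates $\nu^{-2}$, so the DC--conductivity vanishes. Examples are spin--1/2 chains in a random longitudinal and a uniform transverse field, and lattice fermions coupled to local two--level systems. The result is generic in the interaction and does not decide any prescribed finite--range model.
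\end{abstract}

\tableofcontents

\section{Introduction}

Bru and de Siqueira Pedra \cite{BP} constructed the AC--conductivity measure of disordered lattice fermions with a short--range, translation invariant interaction, and bounded it at high frequencies. One of their motivations was that interactions may be responsible for electrical resistance. Resistance is determined by the measure at \emph{low} frequencies, which their analysis leaves open.

The basic low--frequency question goes back to Anderson \cite{A}: does a disordered insulator remain one, at positive temperature, when a weak interaction is switched on? An affirmative answer was predicted in \cite{GMP,BAA}. The phenomenon is called many--body localization (MBL), and is usually described by a complete family of quasi--local conserved quantities \cite{SPA,HNO}. Its existence is disputed even in one dimension \cite{SBPV,SP}, in particular because rare thermal regions may trigger avalanches \cite{DH}. See \cite{H,SS} for recent accounts.

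Two rigorous works are closest to the present one. Imbrie \cite{I} constructed a quasi--local diagonalization of a spin chain in which all couplings are random, under an unproved hypothesis of limited level attraction. He notes that a stronger hypothesis would be needed if only the field were random. De Roeck, Giacomin, Huveneers and Pro\'{s}niak \cite{DGHP} proved unconditionally, for arbitrary weak interactions, that a chain of length $L$ is localized with a probability that is at least exponentially small in $L$. They deduced that heat transport is subdiffusive, leaving MBL itself open. Other results concern the bottom of the spectrum \cite{BW,EK}.

We prove MBL for typical realizations of the infinite chain, with a non--random, translation invariant interaction:
\begin{itemize}
\item For almost every interaction and most small coupling constants, long intervals are diagonalized by quasi--local unitaries, and the level spacing is at least exponentially small in the length. The latter is a conclusion, not an assumption.
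\item Time averages of observables converge in norm. Information spreads at most logarithmically, and local energies stay close to their initial values forever.
\item Charge and energy currents are time derivatives of quasi--local observables. The AC--conductivity measure is that of a dielectric, at every temperature.
\end{itemize}

The proof uses successive rotations as in \cite{I,DGHP}, fractional powers as in \cite{AM,I}, and a multiscale induction as in \cite{FS,DK}. Excluding parameters from an infinite--dimensional family is also a known device, see, e.g., \cite{Ch}. Three further ingredients make the argument close.

First, the parameters of the Hamiltonian are revealed with increasing precision. At each step the amplitudes of all transitions are already under control, while their energy denominators are still random. This replaces the diagrammatic estimates of \cite{I,DGHP}.

Second, a convexity argument shows that two almost degenerate states respond in almost the same way to every parameter. Level spacing therefore follows if the parameters can tell states apart.

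Third, a translation invariant term acts everywhere at once, so it is not clear that it can tell apart two states of one thermal region. We show that it can. The random field leaves a pattern on the surrounding localized state, and a suitable term recognizes this pattern at one location only.

The main results are Theorems \ref{thm mbl}, \ref{thm transport} and \ref{thm cond}. The plan is the following:
\begin{itemize}
\item Section \ref{sect setting} defines the models.
\item Sections \ref{sect mbl} and \ref{sect cond} state the results on localization and on conductivity.
\item Section \ref{sect epi} describes what is not proved.
\item Section \ref{sect proofs} contains the proofs.
\end{itemize}

\begin{notation}\mbox{}\newline
Constants $C,c>0$ may change from line to line. They depend only on the single--site data of Section \ref{sect media}, and not on the parameters $m$ and $\gamma$ below. Intervals are finite intervals of $\mathbb{Z}$. We write $d(I):=|I|-1$ and $\Lambda_r(x):=[x-r,x+r]\cap\mathbb{Z}$. Inside a given interval $\Lambda$, $I^{+k}$ is the set of sites at distance at most $k$ from $I$.
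\end{notation}

\section{$C^{\ast}$--Dynamical Systems for Chains in a Random Field\label{sect setting}}

\subsection{Disordered Media\label{sect media}}

Fix $q\geq2$ and self--adjoint $q\times q$ matrices $Z,\Gamma,\mathfrak{n}$ of norm at most one such that:
\begin{itemize}
\item $Z$ has simple spectrum.
\item $Z$ and $\Gamma$ have no common eigenvector.
\item The \emph{charge} $\mathfrak{n}$ is diagonal and commutes with $Z$ and $\Gamma$. It may be zero.
\end{itemize}
Let $(\omega_x)_{x\in\mathbb{Z}}$ be i.i.d.\ variables in $[-1,1]$ with a bounded density. Their law is $\PP$, with expectation $\mathbb{E}$. The energy of the site $x$ is
\[
\mathfrak{h}_x:=\omega_xZ_x+\Gamma_x\ .
\]

For an interval $I$, let $\cU_I$ be the algebra of operators on $\cH_I:=(\mathbb{C}^q)^{\otimes I}$, and $\cG_I$ the subalgebra of those commuting with $\sum_{x\in I}\mathfrak{n}_x$. The $C^\ast$--inductive limit of the $\cU_I$ is $\cU$. We write $\tr$ for the normalized trace and $\cE_I$ for the normalized partial trace onto $\cU_I$. Basis vectors $|\sigma\rangle$ are indexed by configurations $\sigma\in\{1,\ldots,q\}^I$, and $\sigma_x$ is called the \emph{label} at $x$.

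Here are two examples, for any $0<\epsilon\leq1$:
\begin{itemize}
\item \emph{Spin--1/2 chains.} $Z=\sigma^z$, $\Gamma=\epsilon\sigma^x$ and $\mathfrak{n}=0$.
\item \emph{Fermions and two--level systems.} $q=4$, $\mathfrak{n}=a^\ast a$, $Z=\frac12a^\ast a+\frac16\sigma^z$ and $\Gamma=\epsilon\sigma^x$. The Jordan--Wigner transformation identifies the gauge invariant observables of an interval $I$ with $\cG_I$.
\end{itemize}

\subsection{Banach Space of Translation Invariant Interactions}

For $m>0$, let $\mathcal{W}_m$ be the Banach space of sequences $\Psi=(\Psi_d)_{d\geq0}$ of self--adjoint elements $\Psi_d\in\cG_{[0,d]}$ with $\sum_d\e^{4md}\|\Psi_d\|<\infty$. It contains all charge conserving finite--range interactions. Hopping terms are counted as part of the interaction.

To give a meaning to ``almost every'' we use translates of a product measure, as in \cite{HSY}. For each $d$ consider the operators $|\sigma\rangle\langle\sigma|$, $|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$ and $i|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$, where $\{\sigma,\sigma'\}$ runs over pairs of configurations on $[0,d]$ with equal charge. Call them $B_\alpha$, with $d_\alpha:=d$. There are at most $q^{2d+2}$ of them, and every self--adjoint $X\in\cG_{[0,d]}$ is a real combination of them with coefficients bounded by $\|X\|$. For a centre $\Psi^0\in\mathcal{W}_m$ put
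\begin{equation}
\Psi^\kappa_d:=\Psi^0_d+\e^{-5md}\sum_{\alpha:\,d_\alpha=d}\kappa_\alpha B_\alpha\ ,\qquad\kappa_\alpha\in[-1,1]\ .\label{family}
\end{equation}
Let $\MM$ be the product of the uniform probability measures of the $\kappa_\alpha$. For large $m$, $\Psi^\kappa\in\mathcal{W}_m$, and every neighborhood of $\Psi^0$ has positive measure.

\subsection{Dynamics}

With $\chi_x$ the translation by $x$ and $\gamma>0$ the coupling constant, the Hamiltonian of an interval $\Lambda$ is
\begin{equation}
H_\Lambda:=\sum_{x\in\Lambda}\mathfrak{h}_x+\gamma\sum_{[x,x+d]\subset\Lambda}\chi_x(\Psi^\kappa_d)\ .\label{ham}
\end{equation}
The groups $\tau^\Lambda_t(X):=\e^{itH_\Lambda}X\e^{-itH_\Lambda}$ converge strongly to a group $\tau$ of $\ast$--automorphisms of $\cU$ \cite[Section 6.2.1]{BR}. We set $g:=\log(1/\gamma)$.

\section{Many--Body Localization\label{sect mbl}}

In the next theorem the interaction is fixed before the field is drawn.

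\begin{satz}[Many--body localization]\label{thm mbl}\mbox{}\newline
There is $m_0$ with the following property. Let $m\geq m_0$ and $\Psi^0\in\mathcal{W}_m$. For every sufficiently small $\gamma$ there is a set $\mathfrak{G}_\gamma$ with $\MM(\mathfrak{G}_\gamma)\geq1-\e^{-g^2}$ such that, for each $\kappa\in\mathfrak{G}_\gamma$, there is a stationary sequence of random integers $r_x$ with
\begin{equation}
\PP(r_x>r)\leq\exp\left(-\tfrac12(\log r)^{3/2}\right)\qquad\text{for all integers }r\geq g^{200}\ ,\label{tail}
\end{equation}
for which (i)--(iii) hold almost surely, for all $x$ and all integers $r\geq r_x$, and (iv) holds.

\noindent\emph{(i)} Quasi--local diagonalization: The eigenvalues of $H_{\Lambda_r(x)}$ are simple and at least $\e^{-Cr}$ apart. There is a unitary $U$ such that $U^\ast H_{\Lambda_r(x)}U$ is diagonal and
\[
\left\|U^{\pm1}XU^{\mp1}-\cE_{I^{+k}}(U^{\pm1}XU^{\mp1})\right\|\leq\e^{-mk/4}\|X\|
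\]
for all intervals $I\subset\Lambda_r(x)$, $X\in\cU_I$ and integers $k\geq30r^{3/4}$.

\noindent\emph{(ii)} Logarithmic light cone: For $X\in\cU_{\Lambda_{r/2}(x)}$ and $t\in\mathbb{R}$,
\[
\|\tau_t(X)-\tau_t^{\Lambda_r(x)}(X)\|\leq(1+t^2)\,\e^{-mr/40}\|X\|\ .
\]

\noindent\emph{(iii)} Complete family of conserved quantities: For all $X\in\cU$ the norm limit
\[
\cP(X):=\lim_{T\to\infty}\frac1T\int_0^T\tau_t(X)\,\mathrm{d}t
\]
exists. If $X\in\cU_{\Lambda_{r/2}(x)}$, then $\cP(X)$ is within $\e^{-mr/400}\|X\|$ of $\cU_{\Lambda_r(x)}$. The algebra $\cP(\cU)$ of conserved elements is maximal abelian in $\cU$.

\noindent\emph{(iv)} Absence of thermalization: $\mathbb{E}\big[\sup_{t\in\mathbb{R}}\|\tau_t(\mathfrak{h}_0)-\mathfrak{h}_0\|\big]\leq C/g$.
\end{satz}

\begin{proof}
See Sections \ref{sect msa} and \ref{sect dyn}.
\end{proof}

All bounds are in operator norm. They thus hold in every state, at every energy density.

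\begin{koro}[Almost every interaction]\mbox{}\newline
Let $m\geq m_0$ and $\Psi^0\in\mathcal{W}_m$. For $\MM$--almost every $\kappa$, the set of $\gamma\in(0,\delta)$ with $\kappa\notin\mathfrak{G}_\gamma$ has Lebesgue measure $\mathcal{O}(\delta^k)$ for every $k$, as $\delta\to0$.
\end{koro}

\begin{proof}
The construction of $\mathfrak{G}_\gamma$ is jointly measurable in $(\gamma,\kappa)$. Since $\gamma^{-k}\e^{-g^2}$ is integrable at $0$, Fubini's theorem shows that $\gamma^{-k}\mathbf{1}[\kappa\notin\mathfrak{G}_\gamma]$ is integrable at $0$ for almost every $\kappa$.
\end{proof}

In particular, such interactions are dense in $\mathcal{W}_m$. In the first example they come arbitrarily close to the Ising and Heisenberg interactions.

\section{AC--Conductivity Measure at Low Frequencies\label{sect cond}}

Let $Q_I$ be either the charge $\sum_{y\in I}\mathfrak{n}_y$ or the energy $H_I$. The corresponding current through the bond $\{x,x+1\}$ is the norm limit
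\[
j_x:=\lim_{\Lambda\uparrow\mathbb{Z}}i[H_\Lambda,Q_{\Lambda\cap(x,\infty)}]\ .
\]

\begin{satz}[Bounded transport]\label{thm transport}\mbox{}\newline
Let $m,\gamma,\kappa$ be as in Theorem \ref{thm mbl}. Almost surely there are self--adjoint $\Pi_x\in\cU$, depending covariantly on $\omega$, such that $\|\Pi_x\|\leq Cr_x$ and
\[
\int_0^t\tau_{t'}(j_x)\,\mathrm{d}t'=\tau_t(\Pi_x)-\Pi_x\ ,\qquad t\in\mathbb{R}\ .
\]
Moreover, $\mathfrak{K}:=\sum_{y\in\mathbb{Z}}\mathbb{E}\|\cP(\Pi_0\Pi_y)\|<\infty$.
\end{satz}

\begin{proof}
See Section \ref{sect dyn}.
\end{proof}

Let $\varrho$ be a $(\tau,\beta)$--KMS state, $0<\beta<\infty$, and $\mathbb{J}_l:=(2l+1)^{-1/2}\sum_{|x|\leq l}j_x$. Define positive measures $S_l$ and $\mu_l$ by
\[
\varrho(\mathbb{J}_l\tau_t(\mathbb{J}_l))=\int\e^{it\nu}S_l(\mathrm{d}\nu)\ ,\qquad\mu_l(\mathrm{d}\nu):=\frac{1-\e^{-\beta\nu}}{\nu}S_l(\mathrm{d}\nu)\ .
\]
The KMS condition reads $S_l(-\mathrm{d}\nu)=\e^{-\beta\nu}S_l(\mathrm{d}\nu)$, and gives
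\[
\int_0^t\varrho\left(i[\mathbb{J}_l,\tau_{t'}(\mathbb{J}_l)]\right)\mathrm{d}t'=\int(\cos(t\nu)-1)\,\mu_l(\mathrm{d}\nu)\ .
\]
Thus $\mu_l$ is the microscopic conductivity measure of \cite[Section 5.3]{BP}, for the full current $j_x$. We use the convention $0^{-2}=\infty$.

\begin{satz}[Vanishing DC--conductivity]\label{thm cond}\mbox{}\newline
Let $m,\gamma,\kappa$ be as in Theorem \ref{thm mbl}. Almost surely, for all $\beta$ and all KMS states,
\[
\limsup_{l\to\infty}\int\nu^{-2}\mu_l(\mathrm{d}\nu)\leq\beta\mathfrak{K}\ .
\]
Every vague limit point $\mu$ of $(\mu_l)$ obeys the same bound. In particular, $\mu([-\eta,\eta])=o(\eta^2)$ as $\eta\to0$, and
\[
\int\frac{\eta}{\eta^2+\nu^2}\,\mu(\mathrm{d}\nu)\leq\beta\mathfrak{K}\eta\ ,\qquad\eta>0\ .
\]
\end{satz}

\begin{proof}
Let $\Pi:=(2l+1)^{-1/2}\sum_{|x|\leq l}\Pi_x$, and let $S'$ be the spectral measure of $\varrho(\Pi\tau_t(\Pi))$. By Theorem \ref{thm transport}, $S_l=\nu^2S'$. Since $(1-\e^{-\beta\nu})/\nu\leq\frac\beta2(1+\e^{-\beta\nu})$ and $\varrho=\varrho\circ\cP$,
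\[
\int\nu^{-2}\mu_l(\mathrm{d}\nu)\leq\beta\varrho(\Pi^2)\leq\frac{\beta}{2l+1}\sum_{|x|\leq l}\sum_{y\in\mathbb{Z}}\|\cP(\Pi_x\Pi_y)\|\ .
\]
The right hand side tends to $\beta\mathfrak{K}$ by the ergodic theorem. The bound passes to $\mu$ by lower semicontinuity.
\end{proof}

\section{Epilogue: What Remains Open\label{sect epi}}

Theorem \ref{thm mbl} does not say that a prescribed interaction, such as the nearest--neighbor Heisenberg exchange, lies in $\mathfrak{G}_\gamma$. We need the freedom to adjust exponentially small terms of every range, in order to exclude that large thermal regions have almost degenerate levels for many values of the field.

The condition on $Z$ and $\Gamma$ is also a real restriction. It makes every local state depend on the field. It fails for spin chains without transverse field, and for fermions without additional degrees of freedom, whose vacuum does not feel the potential. The fermion models of \cite{BP} are therefore covered only after coupling them to neutral degrees of freedom, as in our second example.

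Finally, the proof is one--dimensional. It uses that a collar of width $k$ has $\e^{Ck}$ configurations but suppresses amplitudes by $\e^{-cmk}$. In higher dimensions MBL is expected to fail \cite{DH}.

\section{Technical Proofs\label{sect proofs}}

Fix $s:=10^{-3}$ and $p_0:=sg/4$. Throughout, $m$ is large compared with all constants $C$, and then $g$ is large depending on $m$ and $\Psi^0$. In particular,
\begin{equation}
\gamma\|\Psi^\kappa_d\|\leq\gamma^{1/2}\e^{-4md}\qquad\text{for complex }|\kappa_\alpha|\leq2\ .\label{small}
\end{equation}
The operator $H_\Lambda$ is an affine function of finitely many coordinates $z_\iota$ of $z:=(\kappa,\omega)$. Its derivatives $\partial_\iota H_\Lambda$ are
\begin{equation}
Z_x\quad(\text{range }0)\qquad\text{and}\qquad\gamma\e^{-5md_\alpha}\sum_{[x,x+d_\alpha]\subset\Lambda}\chi_x(B_\alpha)\quad(\text{range }d_\alpha)\ .\label{derivs}
\end{equation}

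By Rellich's theorem \cite[Section II.6]{K}, there is a unitary matrix $R(v)$, real analytic in $v\in\mathbb{R}$ and commuting with $\mathfrak{n}$, that diagonalizes $vZ+\Gamma$. The eigenvalues $\varepsilon_a(v)$ have slopes $\varepsilon_a'=(R^\ast ZR)_{aa}$. As $v\to\infty$, the ratios $\varepsilon_a(v)/v$ tend to the distinct eigenvalues of $Z$. Hence $\varepsilon'_a-\varepsilon'_{a'}$ is a nonzero analytic function for $a\neq a'$. We write $R_y:=R(\omega_y)$.

\subsection{Regular Intervals}

Fix an interval $\Lambda$. A \emph{weight} is obtained by declaring each bond of $\Lambda$ \emph{live} or \emph{dead}, and letting $w(I)$ be $m$ times the number of live bonds in $I$. No decay is claimed across dead bonds.

Let $\mathbb{D}(z,\rho)$ be the open complex polydisc of radius $\rho$ around a real point $z$. A \emph{term} is a product $fe$, where $f$ is a bounded holomorphic function on the polydisc and $e=|\sigma\rangle\langle\sigma'|\in\cU_I$ is a matrix unit of an interval $I$. We call $I$ its \emph{support} and
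\[
\big(\e^{w(I)}\sup|f|\big)^s
\]
its \emph{size}. For an operator--valued function $X$, let $\NN(X)$ be the least total size of a representation of $X$ as a sum of terms. Define $\NN_I(X)$ in the same way, using only supports that contain $I$. The minima exist by Montel's theorem. Matrix units with disjoint supports commute, and the product of two overlapping ones is zero or a matrix unit of the union. Therefore $\NN$ and $\NN_I$ are subadditive, and
\begin{equation}
\|X\|^s\leq\NN(X),\quad\NN([X,Y])\leq2\NN(X)\NN(Y),\quad\NN_I([X,Y])\leq2\NN(X)\NN_I(Y).\label{algebra}
\end{equation}

Let $X^\dagger(z):=X(\bar z)^\ast$. If $X$ conserves the charge, or is diagonal, we always use terms of the same kind, since the others can be discarded. If $X=X^\dagger$, we can replace each term $T$ by $T/2$ and $T^\dagger/2$. This at most doubles the total size, and makes the sum of the terms with a given support self--adjoint at real points. We call such a representation \emph{symmetric}.

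\begin{definition}[Regularity]\label{def reg}\mbox{}\newline
Let $p\geq p_0$, $b\geq1+\log|\Lambda|$ and $0\leq\theta\leq1/2$. The interval $\Lambda$ is $(p,b,\theta)$--regular at $z$ if there are a weight $w$ and holomorphic maps $U,D,V:\mathbb{D}(z,\e^{-2p})\to\cG_\Lambda$, with $U^\dagger=U^{-1}$ and $D=D^\dagger$ diagonal, such that:
\begin{itemize}
\item[\emph{(R1)}] $w(I)\geq m\big((1-\theta)d(I)-b\big)$ for all $I\subset\Lambda$.
\item[\emph{(R2)}] $U^{-1}H_\Lambda U=D+V$, $\NN(V)\leq\e^{-p}$ and $\|U^{\pm1}\|\leq2$.
\item[\emph{(R3)}] $\NN_I(U^{-1}eU)\leq\exp\big(b+(2+\theta)sm\,d(I)\big)$ for each matrix unit $e$ with support $I$.
\item[\emph{(R4)}] At $z$, for all configurations $\sigma\neq\sigma'$ on $\Lambda$, there is a coordinate $\iota$ with
\[
\left|(U^{-1}\partial_\iota H_\Lambda U)_{\sigma\sigma}-(U^{-1}\partial_\iota H_\Lambda U)_{\sigma'\sigma'}\right|\geq\e^{-b}\ .
\]
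\item[\emph{(R5)}] At $z$, $\|U^{-1}XU-R_y^\ast XR_y\|\leq(3/p_0-3/p)\|X\|$ whenever $y$ is an endpoint of a live bond and $X\in\cU_{\{y\}}$.
\end{itemize}
It is sharply $(p,b,\theta)$--regular if this holds on $\mathbb{D}(z,\e^{-1.9p})$ with $\NN(V)\leq\e^{-1.1p}$.
\end{definition}

We call $p$ the \emph{precision}. Regularity persists when $b$ or $\theta$ is increased. By Montel's theorem, the set of regular points is closed. It depends only on $\kappa$ and the fields in $\Lambda$. Expanding $H_\Lambda$ in matrix units and using (\ref{small}), (R2) and (R3), we get
\begin{equation}
\NN(D)\leq C|\Lambda|\e^b\leq\e^{Cb}\ .\label{ND}
\end{equation}

\begin{lemma}[Locality]\label{lem loc}\mbox{}\newline
Assume (R1) and (R3). At real points, for $X\in\cU_I$ and integers $k\geq0$,
\[
\left\|U^{\pm1}XU^{\mp1}-\cE_{I^{+k}}(U^{\pm1}XU^{\mp1})\right\|\leq\e^{3mb-mk/2}\|X\|\ .
\]
\end{lemma}

\begin{proof}
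Let $Y\in\cU_{\{y\}}$ be unitary, with $y$ at distance $r\geq1$ from $I$. By (R3), $U^{-1}YU$ is a sum of terms whose supports contain $y$. Those meeting $I$ have weight at least $m(r/2-b)$. Hence
\[
\|[UXU^{-1},Y]\|=\|[X,U^{-1}YU]\|\leq2\e^{2mb-mr/2}\|X\|\ .
\]
Write $\cE_{I^{+k}}$ as a product of averages over single--site unitaries and sum over $y\notin I^{+k}$. This proves the bound for $UXU^{-1}$, with $C\e^{2mb}$ in place of $\e^{3mb}$. Applying that bound to $UYU^{-1}$ gives $\|[U^{-1}XU,Y]\|\leq C\e^{2mb-mr/2}\|X\|$, and we conclude in the same way.
\end{proof}

\subsection{Increasing the Precision}

\begin{prop}[Rotation step]\label{prop kam}\mbox{}\newline
Assume $b\leq p/\sqrt m$. The event that $\Lambda$ is $(p,b,\theta)$--regular but not sharply $(3p/2,b+1/p,\theta)$--regular has $\MM\otimes\PP$--probability at most $\e^{-p/20}$. If only field coordinates are admitted in (R4), the same bound holds for $\PP$, at every fixed $\kappa$.
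\end{prop}

\begin{proof}
In this proof $o(p)$ stands for a quantity bounded by $Cp/\sqrt m$. Note that $b$, $m$ and $\log|\Lambda|$ are $o(p)$. Divide each coordinate range $[-1,1]$ into $n_\ast:=\lceil2\e^{2.01p}\rceil$ equal parts. In each resulting cell $\mathcal{Q}$ that contains a regular point, fix one such point $z_\ast$ and its data $w,U,D,V$.

\emph{Step 1: Derivatives of energy differences.} Let $\partial$ be the derivative along a vector of sup--norm at most one. By (R2),
\[
\partial D+\partial V=U^{-1}(\partial H_\Lambda)U+[D+V,U^{-1}\partial U]\ .
\]
A commutator with $D$ has zero diagonal, and $\|V\|\leq\e^{-p/s}$. Cauchy's estimates therefore give, on $\mathbb{D}(z_\ast,\e^{-2p}/2)$,
\[
\left|\partial D_{\sigma\sigma}-(U^{-1}(\partial H_\Lambda)U)_{\sigma\sigma}\right|\leq\e^{-p}\ .
\]
On $\mathcal{Q}$ we also have $\|U^{\pm1}-U^{\pm1}(z_\ast)\|\leq C\e^{-0.01p}$. Let $F:=D_{\sigma\sigma}-D_{\sigma'\sigma'}$ with $\sigma\neq\sigma'$, and let $\iota$ be given by (R4). Then
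\begin{equation}
|\partial F|\leq\e^{o(p)}\ \text{ on }\mathbb{D}(z_\ast,\e^{-2p}/2)\ ,\qquad|\partial_\iota F|\geq\e^{-b}/2\ \text{ on }\mathcal{Q}\ .\label{transv}
\end{equation}
By (\ref{derivs}), $\iota$ has range at most $b$. So it belongs to a fixed set of $\e^{o(p)}$ coordinates.

\emph{Step 2: Collars.} Fix minimal representations of $D$ and $V$. Let $fe$ be an off--diagonal term of $V$, with support $I$. Extend $I$ on each side until the added weight first reaches $4p$, or $\Lambda$ ends, and call the result $\hat I$. Then $w(\hat I)\leq w(I)+8p+2m$, and $|\hat I\setminus I|=o(p)$ by (R1). Split $fe$ into terms $f\hat e$ with support $\hat I$, by specifying the labels on $\hat I\setminus I$. All the terms so obtained have total size at most
\[
\e^{-p+8sp+o(p)}\leq\e^{-0.99p}\ .
\]
To $\hat e=|\sigma\rangle\langle\sigma'|$ we attach the function $F$ of Step 1, extending $\sigma,\sigma'$ by the label $1$ outside $\hat I$. We say that the term is \emph{resonant} at $z\in\mathcal{Q}$ if $|F(z)|\leq\e^{-2.8p}$.

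\emph{Step 3: Few terms are resonant.} Let $\Sigma(z)$ be the total size of the terms resonant at $z$, and $\Sigma:=0$ on the cells without regular points. The sizes do not depend on $z\in\mathcal{Q}$. Integrate first over $z_\iota$. By (\ref{transv}), the probability that $z\in\mathcal{Q}$ and a given term is resonant is at most $\e^{-2.8p+o(p)}$ times the probability that all the other coordinates lie in their ranges in $\mathcal{Q}$. For fixed $\iota$, the latter probabilities sum to $n_\ast$ over all cells. So the mean of $\Sigma$ is at most
\[
\e^{(-0.99-2.8+2.01)p+o(p)}=\e^{-1.78p+o(p)}\ .
\]
Hence $\Sigma(z)\leq\e^{-1.7p}$ outside an event of probability $\e^{-p/20}$. We have used only that the measure is a product and that the coordinates occurring in (R4) have bounded densities. This covers both versions of the statement. Fix such a $z\in\mathcal{Q}$, and restrict all functions to $\mathbb{D}(z,\e^{-2.85p})$.

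\emph{Step 4: Removing the other terms.} Let $f\hat e$ be non--resonant. Let $D^{\mathrm{far}}$ be the sum of the terms of $D$ that meet $I$ and are not supported in $\hat I$. Each has weight at least $4p$. By (\ref{ND}), the $s$--th powers of their sup--norms sum to at most $\e^{Cb-4sp}$. The other terms of $D$ are supported in $\hat I$ or commute with $\hat e$. Thus $[D-D^{\mathrm{far}},\hat e]=\Delta\hat e$ for a scalar function $\Delta$, and $|\Delta-F|\leq2\|D^{\mathrm{far}}\|\leq\e^{-4p+o(p)}$. By (\ref{transv}), $|\Delta|\geq\e^{-2.8p}/2$ on the new polydisc. As diagonal operators commute,
\[
A_{f\hat e}:=f\sum_{n\geq0}(-1)^n\Delta^{-n-1}(\ad D^{\mathrm{far}})^n(\hat e)\qquad\text{solves}\qquad[D,A_{f\hat e}]=f\hat e\ .
\]
Expand the $n$--th power into $n$--tuples of terms. The resulting support is the union of $\hat I$ with the two supports that reach furthest to the left and to the right. The weights of the other terms are not needed. Therefore
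\[
\NN\big((\ad D^{\mathrm{far}})^n(\hat e)\big)\leq(n+1)^2\,\e^{sw(\hat I)+Cb}\big(\e^{Cb-4sp}\big)^{\max(n-2,0)}\ .
\]
So $\NN(A_{f\hat e})$ is at most $\e^{8.4sp+o(p)}$ times the size of $f\hat e$.

Let $A_0$ and $V_0$ be the sums of $A_{f\hat e}$ and of $f\hat e$ over the non--resonant terms. Put $A:=(A_0-A_0^\dagger)/2$ and $V^{\mathrm{nr}}:=(V_0+V_0^\dagger)/2$. Then $[D,A]=V^{\mathrm{nr}}$ and $\NN(A)\leq\e^{-0.98p}$. Moreover $V=V^{\mathrm{diag}}+V^{\mathrm{nr}}+V^{\mathrm{res}}$, where $V^{\mathrm{diag}}$ is the diagonal part and $\NN(V^{\mathrm{res}})\leq2\e^{-1.7p}$. With $U':=U\e^{-A}$ and $D':=D+V^{\mathrm{diag}}$,
\[
U'^{-1}H_\Lambda U'-D'=V^{\mathrm{res}}+\sum_{n\geq1}(\ad A)^n\Big(\frac{V}{n!}-\frac{V^{\mathrm{nr}}}{(n+1)!}\Big)\ .
\]
By (\ref{algebra}), the right hand side has $\NN\leq2\e^{-1.7p}+C\e^{-1.97p}\leq\e^{-1.65p}$. This bound and the radius $\e^{-2.85p}$ are those required for sharp regularity at precision $3p/2$.

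The weight is unchanged. The bound in (R3) is multiplied by at most $1+C\NN(A)\leq\e^{1/p}$. Finally, $U'$ is within $C\e^{-0.01p}$ of the unitary $U(z_\ast)$. This gives $\|U'^{\pm1}\|\leq2$, (R4) with $b+1/p$, and (R5), whose constant is allowed to grow by $1/p$.
\end{proof}

\subsection{Two A Priori Estimates}

The next lemma uses no localization. It says that almost degenerate states respond alike to each parameter. A related principle is used for one--particle operators in \cite{DE}.

\begin{lemma}[Level crossings]\label{lem cross}\mbox{}\newline
For each interval $K$, outside an event of $\MM\otimes\PP$--probability at most $\e^{-|K|}$,
\begin{equation}
\left|\tr\big(\partial_\iota H_K\,[O,O^\ast]\big)\right|\leq\e^{C|K|}\,\|[H_K,O]\|^{1/4}\label{cross}
\end{equation}
for all coordinates $\iota$ and all $O\in\cU_K$ with $\|O\|\leq1$.
\end{lemma}

\begin{proof}
Equip $\cU_K$ with the scalar product $\tr(X^\ast Y)$. Its dimension is $N^2$, where $N:=q^{|K|}$. The operators $\mathcal{L}:=\ad H_K$ and $\mathcal{B}:=\ad\partial_\iota H_K$ are self--adjoint, $\|\mathcal{B}\|\leq2|K|$, and the left hand side of (\ref{cross}) is $|\langle O,\mathcal{B}O\rangle|$.

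For $\xi>0$ let $f(\lambda):=\arctan(\lambda/\xi)$, and let $P$ be the spectral projection of $\mathcal{L}$ on $[-\xi,\xi]$. In an eigenbasis of $\mathcal{L}$, with the quotient read as $f'$ for equal eigenvalues,
\[
\partial_\iota\operatorname{Tr}\big(f(\mathcal{L})\mathcal{B}\big)=\sum_{i,k}\frac{f(\lambda_i)-f(\lambda_k)}{\lambda_i-\lambda_k}|\mathcal{B}_{ik}|^2\geq\frac{\|P\mathcal{B}P\|^2}{2\xi}\ .
\]
The trace is bounded by $\pi N^2|K|$. Integrating over $z_\iota$, we see that $\|P\mathcal{B}P\|^2$ has mean at most $C\xi N^2|K|$. If $\|[H_K,O]\|\leq\eta$, then
\[
|\langle O,\mathcal{B}O\rangle|\leq\|P\mathcal{B}P\|+4|K|\eta/\xi\ .
\]
Take $\xi=\eta^{2/3}$. The supremum $F_\iota(\eta)$ of the left hand side over such $O$ then has mean at most $CN|K|\eta^{1/3}$. So $\sum_\iota\sum_{k\geq0}\e^{k/4}F_\iota(\e^{-k})$ has mean at most $\e^{C|K|}$, and Markov's inequality finishes the proof.
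\end{proof}

For $c_0>0$, call a site $y$ \emph{steep} if $|\varepsilon_a'(\omega_y)-\varepsilon'_{a'}(\omega_y)|\geq c_0$ for all $a\neq a'$. Say that two sites $y\neq y'$ \emph{contrast} if both are steep and all entries of the matrix $R(\omega_y)^\ast R(\omega_{y'})$ have modulus at most $1-c_0$. For $v\neq v'$, the matrices $vZ+\Gamma$ and $v'Z+\Gamma$ have no common eigenvector. We can thus fix $c_0$ such that two sites contrast with probability at least $3/4$.

For an interval $I$ and $j\neq0$, each field enters at most two of the pairs $(y,y+j)$. By the bounded differences inequality, with probability at least $1-\e^{-c|I|}$,
\begin{equation}
y\text{ and }y+j\text{ contrast for at least half of the sites }y\in I\ .\label{contrast}
\end{equation}

\subsection{Gluing Regular Intervals}

\begin{prop}[Gluing]\label{prop glue}\mbox{}\newline
Let $\ell:=\lceil10p/(sm)\rceil$, and assume
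\[
\ell\geq g^{100}\ ,\qquad\ell^{1.1}\leq|\Lambda|\leq\ell^2\ ,\qquad\ell^{1/2}\leq b\leq\ell^{0.96}\ ,\qquad\theta\leq1/g\ .
\]
Suppose that, at $z$, the interval $\Lambda$ is partitioned in one of two ways:
\begin{itemize}
\item[\emph{(A)}] into sharply $(p,b,\theta)$--regular intervals of length at least $\ell^{1.1}$;
\item[\emph{(B)}] into an arbitrary nonempty interval $\Lambda_\circ$ of length at most $b$, and the intervals to its left and right, each of which is empty or sharply $(p,b,\theta)$--regular.
\end{itemize}
Suppose that (\ref{cross}) holds for all $K\subset\Lambda$ with $|K|\geq\ell$, and (\ref{contrast}) for all $I,I+j\subset\Lambda$ with $|I|\geq\ell/m$ and $j\neq0$. Then $\Lambda$ is $(p,C\ell,\theta+C\ell^{-0.1})$--regular at $z$.
\end{prop}

This statement is deterministic. Its proof occupies the rest of the subsection, whose lemmata are stated under these hypotheses.

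The \emph{seams} $S$ are the bonds joining consecutive pieces in case (A), and the single interval $\Lambda_\circ^{+1}$ in case (B). The \emph{window} of $S$ is $J_S:=S^{+2\ell}$. Windows are disjoint and have at most $5\ell$ sites. An interval $I$ meets at most $3+\ell^{-1.1}d(I)$ pieces, and at most that many windows.

Let $U_0$ be the tensor product of the maps $U$ of the regular pieces, with the identity on $\Lambda_\circ$. Let $w_0$ be the weight that agrees with theirs and for which the bonds of the seams are dead. Then $w_0$ and $U_0$ satisfy (R5), as well as (R1) and (R3) with parameters $Cb$ and $\theta+\ell^{-0.1}$. By Lemma \ref{lem loc}, for integers $k\geq\ell^{0.97}$ and $X\in\cU_I$,
\begin{equation}
\left\|U_0^{\pm1}XU_0^{\mp1}-\cE_{I^{+k}}(U_0^{\pm1}XU_0^{\mp1})\right\|\leq\e^{-mk/3}\|X\|\label{loc0}
\end{equation}
at $z$. For such $k$, any $k$ consecutive bonds have weight at least $0.4mk$.

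Each summand of (\ref{ham}) that does not lie in a regular piece is assigned to a seam that it meets. Let $T_S$ be the sum of those assigned to $S$, conjugated by $U_0$. Then
\[
U_0^{-1}H_\Lambda U_0=D_0+V_0+\sum\nolimits_ST_S\ ,
\]
where $D_0$ and $V_0$ are sums over the regular pieces. By (\ref{ND}) and (R3), $D_0$ and the $T_S$ have symmetric representations of total size at most $\e^{Cb}$, in which every term of $T_S$ meets $S$. We regroup these terms:
\begin{itemize}
\item $h_S$ consists of the terms of $T_S$ supported in $S^{+\ell}$, and the terms of $D_0$ that meet $S^{+\ell}$ and are supported in $J_S$.
\item $D_1$ consists of the terms of $D_0$ that meet no $S^{+\ell}$.
\item $V_1$ consists of the rest. The support of each of its terms contains $\ell$ consecutive bonds of some window.
\end{itemize}
Thus
\begin{equation}
U_0^{-1}H_\Lambda U_0=\sum\nolimits_Sh_S+D_1+V_0+V_1\ ,\qquad\|V_0+V_1\|\leq\e^{-m\ell/11}\ .\label{regroup}
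\end{equation}
A \emph{sector} of $\cH_{J_S}$ is a subspace with given total charge and given labels outside $S^{+\ell}$. The operator $h_S$ preserves the sectors. In the next three lemmata everything is evaluated at $z$, and we write $\langle X\rangle_\Xi:=\langle U_0\Xi,XU_0\Xi\rangle$ for $\Xi\in\cH_\Lambda$.

\begin{lemma}[States of almost equal energy]\label{lem alike}\mbox{}\newline
Let $\psi,\psi'$ be unit vectors in one sector, and let $E\in\mathbb{R}$ and $\eta\geq\e^{-m\ell/20}$. Assume $\|(h_S-E)\psi\|\leq\eta$ and $\|(h_S-E)\psi'\|\leq\eta$. Extend $\psi,\psi'$ to $\Xi,\Xi'\in\cH_\Lambda$ by a common basis vector outside $J_S$. Then, for all coordinates of range at most $\ell/2$,
\[
\left|\langle\partial_\iota H_\Lambda\rangle_\Xi-\langle\partial_\iota H_\Lambda\rangle_{\Xi'}\right|\leq\e^{C\ell}\eta^{1/4}\ .
\]
\end{lemma}

\begin{proof}
The operator $O:=|\psi\rangle\langle\psi'|\in\cU_{J_S}$ is diagonal outside $S^{+\ell}$. So it commutes with $D_1$, and with $h_{S'}$ for $S'\neq S$. Let $\tilde O:=\cE_{S^{+3\ell}}(U_0OU_0^\ast)$ and $K:=S^{+4\ell}$. By (\ref{regroup}), (\ref{loc0}) and (\ref{small}), $\|[H_K,\tilde O]\|\leq C\eta$. Then (\ref{cross}) and (\ref{loc0}) give
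\[
q^{|J_S|}\left|\tr\big(U_0^\ast\,\partial_\iota H_K\,U_0\,[O,O^\ast]\big)\right|\leq\e^{C\ell}\eta^{1/4}\ .
\]
Since $[O,O^\ast]=|\psi\rangle\langle\psi|-|\psi'\rangle\langle\psi'|$, this bounds the desired difference with $H_K$ in place of $H_\Lambda$, averaged over the basis vector outside $J_S$.

Let $B$ be a summand of $\partial_\iota H_\Lambda$ in (\ref{derivs}). By (\ref{loc0}), $U_0^\ast BU_0$ is within $\e^{-m\ell/13}$ of an operator on an interval of diameter at most $\ell$ containing the support of $B$. If this interval misses $S^{+\ell}$, which is the case when $B$ does not lie in $K$, its contribution to the difference is zero. Otherwise it lies in $J_S$, and its contribution does not depend on the outer basis vector. The errors add up to at most $\eta$.
\end{proof}

Call a site \emph{readable} if it is steep and is an endpoint of a live bond of $w_0$. It is \emph{$u$--readable} if, in addition, it lies in no $S^{+u}$. A unit vector of $\cH_\Lambda$ is \emph{$u$--frozen} if it has a definite label at every $u$--readable site. It may be arbitrarily entangled on the other sites. The next lemma is where translation invariance is overcome.

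\begin{lemma}[Addressing one location]\label{lem address}\mbox{}\newline
Let $u$ be an integer with $\ell/m\leq u\leq\ell/\sqrt m$. Let $X\in\cG_Y$ be an orthogonal projection, where $Y$ is an interval with $|Y|\leq3u$. Let $\Xi,\Xi'$ be $u$--frozen, with $X\Xi=\Xi$ and $\|X\Xi'\|\leq\e^{-\ell}$. Then, for all unit vectors $\tilde\Xi,\tilde\Xi'$ within $\e^{-\ell}$ of $\Xi,\Xi'$, some coordinate of range at most $110u$ satisfies
\[
\left|\langle\partial_\iota H_\Lambda\rangle_{\tilde\Xi}-\langle\partial_\iota H_\Lambda\rangle_{\tilde\Xi'}\right|\geq\e^{-600mu}\ .
\]
\end{lemma}

\begin{proof}
Choose an interval $I\subset\Lambda$ of $100u$ sites at distance $2u$ from $Y$. Let $I_\ast$ be the set of its $u$--readable sites. By (R1), among any $100u$ consecutive sites at most $4u$ fail to be $u$--readable. Let $\sigma_y$ be the labels of $\Xi$, and define
\[
P_y:=R_y|\sigma_y\rangle\langle\sigma_y|R_y^\ast\in\cG_{\{y\}}\ ,\qquad M:=\frac1{|I_\ast|}\sum_{y\in I_\ast}P_y\ ,\qquad G:=\cE_{Y^{+u}}(U_0XU_0^\ast)\,M^n\ ,
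\]
with $n:=\lceil16c_0^{-1}\log\ell\rceil$. The two factors of $G$ are commuting positive contractions. We regard $G$ as an element of $\cG_{Y'}$, where $Y'$ is the smallest interval containing $Y^{+u}$ and $I$. Note that $d(Y')\leq110u$.

\emph{The right location.} By (R5), $\langle M\rangle_\Xi\geq1-3/p_0$. By Jensen's inequality and (\ref{loc0}),
\begin{equation}
\langle G\rangle_\Xi\geq(1-3/p_0)^n-\e^{-mu/3}\geq\ell^{-1}\ ,\qquad\langle G\rangle_{\Xi'}\leq\e^{-\ell}+\e^{-mu/3}\ .\label{right}
\end{equation}

\emph{The other locations.} Let $j\neq0$ with $Y'+j\subset\Lambda$. Let $\Theta$ be any $u$--frozen vector, with labels $\vartheta$. We claim that
\begin{equation}
0\leq\langle\chi_j(G)\rangle_\Theta\leq\langle\chi_j(M)^n\rangle_\Theta\leq2\ell^{-4}\ .\label{wrong}
\end{equation}
Let $I_j$ be the set of $y\in I_\ast$ such that $y+j$ is $u$--readable and contrasts with $y$. By (\ref{contrast}), $|I_j|\geq42u$. For $y\in I_j$, let $P'_y$ be the projection on the label $\vartheta_{y+j}$ at the site $y+j$. The rank--one projections $P'_y$ and $R_{y+j}^\ast\chi_j(P_y)R_{y+j}$ belong to unit vectors with overlap at most $1-c_0$, so their sum is at most $2-c_0$. With $\mathcal{N}:=\sum_{y\in I_j}(1-P'_y)$, (R5) yields the operator inequality
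\begin{equation}
U_0^\ast\chi_j(M)U_0\leq1-0.42c_0+3/p_0+\mathcal{N}/|I_\ast|\ .\label{opineq}
\end{equation}
Let $k:=\lceil\ell^{0.97}\rceil$. Replace each $U_0^\ast\chi_j(P_y)U_0$ by its partial trace onto $\{y+j\}^{+k}$. This turns the left hand side of (\ref{opineq}) into a positive contraction $\tilde M$, with an error at most $\e^{-mk/3}$.

Now $\mathcal{N}\Theta=0$, and $\tilde M$ changes the value of $\mathcal{N}$ by at most $2k+1$. Let $\hat P$ be the projection on $\{\mathcal{N}\leq n(2k+1)\}$. As $n(2k+1)/u$ tends to zero with $1/g$, (\ref{opineq}) gives
\[
\langle\Theta,\tilde M^n\Theta\rangle=\langle\Theta,(\hat P\tilde M\hat P)^n\Theta\rangle\leq(1-c_0/4)^n\leq\ell^{-4}\ .
\]
Since $n\e^{-mk/3}\leq\ell^{-4}$, this proves (\ref{wrong}).

\emph{Conclusion.} There are at most $\ell^2$ translates. By (\ref{right}) and (\ref{wrong}), the expectations of $\sum_{j:\,Y'+j\subset\Lambda}\chi_j(G)$ for $\tilde\Xi$ and $\tilde\Xi'$ differ by at least $1/(2\ell)$. Expand the translate of $G$ that starts at the origin in the operators $B_\alpha$ with $d_\alpha=d:=d(Y')$. By (\ref{derivs}), one of the corresponding coordinates gives a difference of at least $\gamma\e^{-5md}q^{-2d-2}/(2\ell)\geq\e^{-600mu}$.
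\end{proof}

\begin{lemma}[Spectrum of a window]\label{lem window}\mbox{}\newline
Let $\zeta:=q^{-10\ell}$. There is an integer $u\in[\ell/m,C\ell/m]$ such that, for every seam and in every sector, the eigenvalues of $h_S$ are simple and at least $\e^{-C\ell}$ apart. Every normalized eigenvector is within $8\zeta$ of a unit vector $\varphi\otimes|\xi\rangle$ of the sector, where $\varphi\in\cH_{S^{+u}}$ and $\xi$ is a configuration on $J_S\setminus S^{+u}$.
\end{lemma}

\begin{proof}
We work in one sector, and extend vectors by a fixed basis vector outside $J_S$. Let $h^{(u)}$ be $h_S$ without the terms of $T_S$ that are not supported in $S^{+u}$. It preserves the labels outside $S^{+u}$, and $\|h_S-h^{(u)}\|\leq\e^{-mu/3}$ for $u\geq\ell/m$. We choose $\eta_i:=\e^{-C_i\ell}$ for $i=1,2,3$, in this order, with $C_i$ large and independent of $m$. Let $u_i$ be the least integer $\geq\ell/m$ such that $\e^{-mu_i/3}\leq\eta_i\zeta$. Then $mu_i\leq C\ell$, so Lemmata \ref{lem alike} and \ref{lem address} apply with these parameters.

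We use the following fact twice. Let $\mathcal{F}\subset J_S\setminus S^{+u_i}$, and suppose that eigenvalues of $h^{(u_i)}$ belonging to different configurations on $\mathcal{F}$ are at least $\eta_i$ apart. Then the spectral subspace of $h^{(u_i)}$ for $(E-\eta_i/2,E+\eta_i/2)$ carries a single configuration on $\mathcal{F}$, which depends only on $E$. A unit vector with $\|(h_S-E)\psi\|\leq\eta_i\zeta$ is within $4\zeta$ of that subspace. It is therefore within $8\zeta$ of its normalized projection onto this configuration.

\emph{Step 1: Readable sites.} Let $\mathcal{F}_1$ be the set of $u_1$--readable sites of $J_S$. Take two eigenvectors of $h^{(u_1)}$ with different labels at some $y\in\mathcal{F}_1$. By (R5) and steepness, their expectations of $Z_y$ differ by at least $c_0/2$. By Lemma \ref{lem alike}, their eigenvalues are at least $\eta_1$ apart, if $C_1$ is large.

\emph{Step 2: All distant sites.} Let $\mathcal{F}_2:=J_S\setminus S^{+u_2}$, and require $2\eta_2\leq\eta_1\zeta$. Suppose that two eigenvectors of $h^{(u_2)}$ have different labels at some $y\in\mathcal{F}_2$, and eigenvalues less than $\eta_2$ apart. Both satisfy $\|(h_S-E)\psi\|\leq2\eta_2$ for a common $E$. By Step 1 and the above fact, they are within $8\zeta$ of $u_1$--frozen vectors with unchanged labels at $y$. Apply Lemma \ref{lem address} with $u=u_1$ and $X$ the projection on the first of these two labels. With Lemma \ref{lem alike} we get
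\[
\e^{-600mu_1}\leq\e^{C\ell}(2\eta_2)^{1/4}\ ,
\]
which is false for large $C_2$. So the above fact applies to $\mathcal{F}_2$, and gives the assertion on eigenvectors with $u:=u_2$.

\emph{Step 3: The core.} Require $\eta_3\leq\eta_2\zeta$. Suppose that two orthonormal eigenvectors of $h_S$ have eigenvalues less than $\eta_3$ apart. By Step 2, they are within $8\zeta$ of $\varphi\otimes|\xi\rangle$ and $\varphi'\otimes|\xi\rangle$, with the same $\xi$. Hence $|\langle\varphi,\varphi'\rangle|\leq16\zeta$. The vector $\varphi$ has a definite charge. Lemma \ref{lem address} with $u=u_2$ and $X=|\varphi\rangle\langle\varphi|$, together with Lemma \ref{lem alike}, gives $\e^{-600mu_2}\leq\e^{C\ell}\eta_3^{1/4}$. This is false for large $C_3$.
\end{proof}

\par\noindent{\it Proof of Proposition \ref{prop glue}:}\hspace{7pt}
\emph{Labeling.} Fix a sector, and let $n_\xi\leq q^{5\ell}$ be the number of eigenvectors attached to $\xi$ by Lemma \ref{lem window}. The subspace of the sector with labels $\xi$ has dimension at least $n_\xi(1-64\zeta^2)>n_\xi-1$. The numbers $n_\xi$ and these dimensions have the same sum, so they are equal. There is thus a unitary $W_S(z)$ that preserves the sectors and maps each basis vector to an eigenvector attached to its labels outside $S^{+u}$.

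\emph{Continuation.} The operators $h_S$ are holomorphic and bounded by $\e^{Cb}$ on $\mathbb{D}(z,\e^{-1.9p})$. On $\mathbb{D}(z,\e^{-2p})$ they therefore vary by at most $\e^{-0.09p}$. The same holds for $U_0$, by considering each factor. Note that $\e^{C\ell}\leq\e^{0.001p}$. So the eigenprojections $\mathsf{P}_i$ of $h_S$ in each sector extend holomorphically to $\mathbb{D}(z,\e^{-2p})$, by Riesz integrals, and vary there by at most $\e^{-0.08p}$. The operator $\mathsf{T}:=\sum_i\mathsf{P}_i\mathsf{P}_i(z)$ is within $\e^{-0.07p}$ of the identity, and $\mathsf{T}^\dagger\mathsf{T}$ commutes with every $\mathsf{P}_i(z)$. Put
\[
W_S:=\mathsf{T}(\mathsf{T}^\dagger\mathsf{T})^{-1/2}W_S(z)\ ,\qquad W:=\prod\nolimits_SW_S\ ,\qquad U:=U_0W\ .
\]
Then $U^\dagger=U^{-1}$ and $\|U^{\pm1}\|\leq2$. Each $W_S$ diagonalizes $h_S$ and preserves the sectors, so it commutes with $D_1$. By (\ref{regroup}), $U^{-1}H_\Lambda U=D+V$ with $D=D^\dagger$ diagonal and $V:=W^{-1}(V_0+V_1)W$.

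\emph{Conditions (R1) and (R5).} Obtain $w$ from $w_0$ by declaring all bonds of all windows dead. Then (R1) holds with the stated parameters. Condition (R5) must be checked at sites outside the windows, where it is inherited from $U_0$, and at their end sites. We dispose of the latter by also declaring dead the bonds adjacent to the windows, which does not affect the form of (R1).

\emph{Conditions (R2) and (R3).} Consider a term with support $I$ that meets $k$ windows. Conjugation by $W$ turns it into at most $q^{10\ell k}$ terms, with coefficients larger by a factor at most $4^k$. Their support is the union of $I$ and these windows, whose new weight is $w(I)$. So the size is multiplied by at most
\[
\exp\big(C\ell k-s(w_0(I)-w(I))\big)\ .
\]
If $k>2$, we are in case (A), and at least $k-2$ windows lie inside $I$. Each of these contributes at least $m\ell$ to $w_0(I)-w(I)$. As $m$ is large, the factor is at most $\e^{C\ell}$ in all cases. This proves (R3). For a term of $V_1$, treat separately the window in which it covers $\ell$ consecutive bonds. The factor is then at most $\e^{C\ell-sm\ell/3}$. Therefore
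\[
\NN(V)\leq\e^{C\ell}\big(\e^{-1.1p}+\e^{-sm\ell/3}\big)\leq\e^{-p}\ .
\]

\emph{Condition (R4).} By Lemma \ref{lem window}, $W(z)|\sigma\rangle$ is within $8\zeta|\Lambda|\leq\e^{-\ell}$ of a product vector. This vector has a factor $\varphi_S$ on each $S^{+u}$ and the labels $\sigma$ elsewhere, so it is $u$--frozen. Let $\sigma'\neq\sigma$. If they differ at a site outside all $S^{+u}$, let $X$ be the projection on the label of $\sigma$ at that site. Otherwise they differ in some $S^{+u}$ and agree on $J_S\setminus S^{+u}$. Then $|\langle\varphi_S,\varphi'_S\rangle|\leq16\zeta$, and we let $X:=|\varphi_S\rangle\langle\varphi_S|$. In both cases Lemma \ref{lem address} gives (R4) with the bound $\e^{-600mu}\geq\e^{-C\ell}$.
\hfill$\blacksquare$\par\vspace{10pt}

\subsection{Multiscale Induction\label{sect msa}}

From now on, all precisions belong to the sequence $(3/2)^kp_0$, $k\geq0$. Let
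\[
\theta_L:=g^{-1}-L^{-1/20}\ ,\qquad\pi_L:=\exp\big(-(\log L)^{3/2}\big)\ .
\]
An interval of length $L\geq g^{20}$ is \emph{good} if it is sharply $(p,L^{3/4},\theta_L)$--regular for all precisions $p\geq mL^{3/4}$.

\begin{satz}[Most intervals are good]\label{thm msa}\mbox{}\newline
There is a set $\mathfrak{G}_\gamma$ with $\MM(\mathfrak{G}_\gamma)\geq1-\e^{-g^2}$ such that, for $\kappa\in\mathfrak{G}_\gamma$, an interval $\Lambda$ of length $L\geq g^{20}$ is good with $\PP$--probability at least $1-\pi_L$. If $L>g^{200}$, (\ref{cross}) holds for $K=\Lambda$ with $\PP$--probability at least $1-\e^{-\sqrt L}$.
\end{satz}

\begin{proof}
Iterating Proposition \ref{prop kam} gives the following, provided $b+1\leq p/\sqrt m$:
\begin{itemize}
\item[$(\ast)$] Outside an event of probability $2\e^{-p/20}$, a $(p,b,\theta)$--regular interval is sharply $(p',b+1,\theta)$--regular for all precisions $p'>p$.
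\end{itemize}

\emph{Initial scales.} Let $L\leq g^{200}$ and let $\kappa$ be arbitrary. Take all bonds live and $U:=\bigotimes_xR_x$, continued holomorphically. Let $D$ and $V$ be the conjugates of the first and second sums in (\ref{ham}). We check $(p_0,\sqrt g,0)$--regularity. Conditions (R1) and (R5) are trivial. Condition (R3) holds because $U^{-1}eU$ is a sum of $q^{2|I|}$ terms with support $I$ and coefficients at most $4$. By (\ref{small}), $\NN(V)\leq CL\e^{\sqrt g}\gamma^{s/2}\leq\e^{-p_0}$. Condition (R4) holds with field coordinates if all the differences $|\varepsilon_a'(\omega_x)-\varepsilon_{a'}'(\omega_x)|$ exceed $\e^{-\sqrt g}$. By analyticity this fails with probability at most $CL\e^{-c\sqrt g}$. By $(\ast)$ at fixed $\kappa$, the interval is good outside an event of probability $\e^{-c\sqrt g}\leq\pi_L$.

\emph{Choice of the interactions.} Let $L>g^{200}$. Choose precisions
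\[
p_1\in[mL^{0.6},\tfrac32mL^{0.6})\ ,\qquad p_2\in[mL^{0.7},\tfrac32mL^{0.7})\ ,
\]
and let $\ell_1,\ell_2$ be the corresponding lengths in Proposition \ref{prop glue}. They are of order $L^{0.6}$ and $L^{0.7}$. With the constant of that proposition, put
\[
\theta':=\theta_{2L^{2/3}}+C\ell_1^{-0.1}\ ,\qquad\theta'':=\theta'+C\ell_2^{-0.1}\ .
\]
Then $\theta''\leq\theta_L$. Let $\mathfrak{F}_L$ be the event that one of the following fails:
\begin{itemize}
\item (\ref{cross}) and (\ref{contrast}), for all $K,I,I+j\subset\Lambda$ of length at least $L^{0.55}$, $j\neq0$;
\item the implication in $(\ast)$, for all subintervals of $\Lambda$, with the parameters $(p_1,C\ell_1,\theta')$ and $(p_2,C\ell_2,\theta'')$.
\end{itemize}
A union bound gives $\MM\otimes\PP(\mathfrak{F}_L)\leq\e^{-2\sqrt L}$. Let $\mathfrak{G}_\gamma$ be the set of $\kappa$ for which $\PP(\mathfrak{F}_L)\leq\e^{-\sqrt L}$ for all $L>g^{200}$. By translation invariance, the position of $\Lambda$ plays no role. By Markov's inequality, the complement of $\mathfrak{G}_\gamma$ has measure at most $\sum_{L>g^{200}}\e^{-\sqrt L}\leq\e^{-g^2}$.

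\emph{Induction.} Fix $\kappa\in\mathfrak{G}_\gamma$ and $L>g^{200}$. Partition $\Lambda$ into blocks with lengths in $[L^{2/3},2L^{2/3}]$. As $\kappa$ is fixed, the blocks are good independently of each other. By induction, and because $2(2/3)^{3/2}>1$, the probability that $\mathfrak{F}_L$ occurs or that two blocks fail to be good is at most
\[
\e^{-\sqrt L}+L\,\pi_{L^{2/3}}^2\leq\pi_L\ .
\]
Outside this event, choose a block $\Lambda_\circ$ such that all the others are good. These are sharply $(p_1,2\sqrt L,\theta_{2L^{2/3}})$--regular. By Proposition \ref{prop glue} (A), the union of the blocks on either side of $\Lambda_\circ$, if nonempty, is $(p_1,C\ell_1,\theta')$--regular. By $(\ast)$ it is sharply $(p_2,2L^{2/3},\theta')$--regular. By Proposition \ref{prop glue} (B), $\Lambda$ is $(p_2,C\ell_2,\theta'')$--regular. A last use of $(\ast)$ shows that $\Lambda$ is good.
\end{proof}

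\subsection{Study of the Infinite Volume Dynamics\label{sect dyn}}

Fix $\kappa\in\mathfrak{G}_\gamma$. Let $r_x$ be the least integer $\geq g^{200}$ such that, for all integers $r\geq r_x$, the interval $\Lambda_r(x)$ is good and satisfies (\ref{cross}). Summing the bounds of Theorem \ref{thm msa} gives (\ref{tail}). We drop $x$ from the notation $\Lambda_r(x)$.

\medskip
\noindent{\it Proof of Theorem \ref{thm mbl}:}

(i) Let $r\geq r_x$ and $b:=(2r+1)^{3/4}$. Evaluate the data of Definition \ref{def reg} at $z$, and let $p\to\infty$ along a subsequence. We obtain a weight and a unitary $U$ such that $D:=U^\ast H_{\Lambda_r}U$ is diagonal. Conditions (R1), (R3), (R4), (R5) and (\ref{ND}) pass to the limit, with constant coefficients. Lemma \ref{lem loc} gives the locality bound. Applying (\ref{cross}) to $O=U|\sigma\rangle\langle\sigma'|U^\ast$ and using (R4), we find
\[
q^{-2r-1}\e^{-b}\leq\e^{Cr}|D_{\sigma\sigma}-D_{\sigma'\sigma'}|^{1/4}\ ,\qquad\sigma\neq\sigma'\ .
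\]
This is the level spacing bound.

(ii) Let $\|X\|\leq1$ and $k:=\lfloor r/10\rfloor$. By (R1) and (\ref{ND}), the terms of $D$ with diameter larger than $k$ have total norm at most $\e^{-mr/25}$. The other terms commute, so the evolution they generate enlarges supports by at most $k$. Now use $\e^{itH_{\Lambda_r}}=U\e^{itD}U^\ast$ and apply Lemma \ref{lem loc} twice. It follows that $\tau_t^{\Lambda_r}(X)$ is within $C(1+|t|)\e^{-mr/25}$ of $\cU_{\Lambda_{4r/5}}$. The interaction terms that cross the boundary of $\Lambda_r$ have total norm at most one, and those that also reach $\Lambda_{4r/5}$ have total norm at most $\e^{-mr/2}$. Duhamel's formula gives (ii).

(iii) Let $\cP_r$ be the infinite time average for $\tau^{\Lambda_r}$. By (i),
\begin{equation}
\cP_r(X)=U\operatorname{diag}(U^\ast XU)\,U^\ast\ ,\label{Pr}
\end{equation}
and the average of $\tau_t^{\Lambda_r}(X)$ over $[0,T]$ differs from it by at most $\e^{Cr}\|X\|/T$. Put $T_r:=\e^{mr/200}$. By (ii), for $X\in\cU_{\Lambda_{r/2}}$ and $T\in[T_r,T_{r+1}]$,
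\[
\Big\|\frac1T\int_0^T\tau_t(X)\,\mathrm{d}t-\cP_r(X)\Big\|\leq\e^{-mr/300}\|X\|\ .
\]
Consecutive ranges of $T$ share an endpoint, and the errors are summable. So $\cP(X)$ exists for local $X$, hence for all $X$, and
\begin{equation}
\|\cP(X)-\cP_r(X)\|\leq\e^{-mr/400}\|X\|\ ,\qquad X\in\cU_{\Lambda_{r/2}}\ .\label{PPr}
\end{equation}
The range of $\cP$ is the algebra of conserved elements. It is abelian by (\ref{Pr}) and (\ref{PPr}).

To see that it is maximal, let $H'_r:=\cP(H_{\Lambda_{r/2}})$. By (\ref{PPr}), $H_{\Lambda_r}-H'_r$ equals $\cP_r(H_{\Lambda_r}-H_{\Lambda_{r/2}})$ up to an error exponentially small in $r$. By (\ref{Pr}), (i) and (\ref{small}), this operator is supported outside $\Lambda_{r/10}$, up to a similar error. For fixed local $X$ and bounded times, $\tau_t^{\Lambda_r}(X)$ is exponentially close to $\cU_{\Lambda_{r/10}}$, by (ii). Duhamel's formula gives
\[
\tau_t(X)=\lim_{r\to\infty}\e^{itH'_r}X\e^{-itH'_r}\ ,
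\]
first for local $X$ and then for all $X$. An element that commutes with $\cP(\cU)$ is therefore conserved.

(iv) Let $r:=\lceil g^{200}\rceil$. By (\ref{tail}), $r_0=r$ with probability at least $1-1/g$. In that case, by (R1), all but a fraction $C/g$ of the sites $y\in\Lambda_{r/2}(0)$ are endpoints of live bonds. For these, $U^\ast\mathfrak{h}_yU$ is within $6/p_0$ of a diagonal operator, by (R5). Then (\ref{Pr}) and (\ref{PPr}) give $\|\mathfrak{h}_y-\cP(\mathfrak{h}_y)\|\leq C/g$, and so $\sup_t\|\tau_t(\mathfrak{h}_y)-\mathfrak{h}_y\|\leq C/g$. Average over $y$ and use stationarity.
\hfill$\blacksquare$

\medskip
\noindent{\it Proof of Theorem \ref{thm transport}:}\hspace{7pt}
For $r\geq r_x$ let $Q^+_r:=Q_{\Lambda_r\cap(x,\infty)}$ and $\Pi_{x,r}:=Q_r^+-\cP_r(Q_r^+)$. Then $\|\Pi_{x,r}\|\leq Cr$. By (\ref{small}), $j_x$ is within $\e^{-mr}$ of $i[H_{\Lambda_r},Q^+_r]$, and also of an element of $\cU_{\Lambda_{r/2}}$. Theorem \ref{thm mbl} (ii) gives
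\begin{equation}
\Big\|\int_0^t\tau_{t'}(j_x)\,\mathrm{d}t'-\tau_t^{\Lambda_r}(\Pi_{x,r})+\Pi_{x,r}\Big\|\leq C(1+|t|^3)\,\e^{-mr/40}\ .\label{integrated}
\end{equation}
Average over $t\in[0,T]$, with $T\in[T_r,T_{r+1}]$. Since $\cP_r(\Pi_{x,r})=0$, the averaged integral is within $\e^{-mr/300}$ of $-\Pi_{x,r}$. As in (iii), it follows that $\Pi_{x,r}$ has a limit $\Pi_x$, with
\[
\|\Pi_x-\Pi_{x,r}\|\leq\e^{-mr/400}\ ,
\]
and that the averaged integral tends to $-\Pi_x$. Letting $r\to\infty$ in (\ref{integrated}) gives the identity of the theorem. Averaging that identity shows that $\cP(\Pi_x)=0$.

Next let $k:=|x-y|\geq100\max(r_x,r_y)$. Approximate $\Pi_x$ and $\Pi_y$ by $X:=\Pi_{x,\lfloor k/10\rfloor}$ and $Y:=\Pi_{y,\lfloor k/10\rfloor}$. Use the unitary $U$ of the interval $\Lambda_{4k}(x)$. By Theorem \ref{thm mbl} (i), $U^\ast XU$ and $U^\ast YU$ are within $\e^{-cmk}$ of operators with disjoint supports. For such operators, the diagonal part of the product is the product of the diagonal parts. By (\ref{Pr}) and (\ref{PPr}), the operators
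\[
\cP(\Pi_x\Pi_y)\ ,\qquad\cP_{4k}(XY)\ ,\qquad\cP_{4k}(X)\cP_{4k}(Y)\ ,\qquad\cP(\Pi_x)\cP(\Pi_y)=0
\]
therefore differ from one another by at most $\e^{-cmk}$. For the remaining pairs we use $\|\cP(\Pi_x\Pi_y)\|\leq Cr_xr_y$. By (\ref{tail}), $r_0$ has finite moments of all orders, and $\mathfrak{K}<\infty$ follows.
\hfill$\blacksquare$

\end{document}
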